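\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}

\def\G{{\mathcal G}}
\def\D{{\mathcal D}}
\def\I{{\mathcal I}}
\def\V{{\mathcal V}}
\def\cO{{\mathcal O}}
\def\m{{\mathfrak m}}
\def\rH{{\rm H}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\Gm{{\mathbb G}_m}
\def\Hom{{\rm Hom}}
\def\dv{{\rm div}}
\def\dlog{{\rm dlog}\,}
\def\perf{{\rm perf}}
\def\ra{\rightarrow}

\title[Fields with the Galois group of a function field]{Fields with the Galois group\\ of a function field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all fields whose absolute Galois group is isomorphic to that of a given function field of dimension $\ge 2$ over an arbitrary ground field.
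\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sect:intro}

This paper is about recognizing a field from its absolute Galois group. The reconstruction theorems of birational anabelian geometry compare two fields which are both known in advance to be function fields. We drop this assumption on one of them: given a function field $K$, we ask for \emph{all} fields with the same Galois group as $K$. Answers of this kind are classical for the real and the $p$-adic numbers. They contain both the reconstruction of the field and the birational section conjecture over it. Earlier work is discussed in Section~\ref{sect:back}.

A \emph{function field of dimension $d$} is a finitely generated extension $K/k$ of transcendence degree $d$. For a field $F$, we write $\bar F$ for an algebraic closure, $F^{\perf}$ for the perfect closure, and $\G_F={\rm Aut}(\bar F/F)$. The maximal pro-$\ell$ Galois extension of $F$ is denoted by $F(\ell)$, and its group by $\G_{F,\ell}$. Homomorphisms of profinite groups are continuous.

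\begin{defi}
Let $K$ and $F$ be fields.
\begin{enumerate}
\item A place $\phi:\bar F\ra \bar K\cup\{\infty\}$ \emph{induces} a homomorphism $\Psi:\G_K\ra\G_F$ if
\begin{equation}
\label{eqn:equiv}
\phi(\Psi(\sigma)x)=\sigma\phi(x)\quad\text{for all } \sigma\in\G_K \text{ and all } x.
\end{equation}
\item $F$ is a \emph{thickening} of $K$ if it has a henselian valuation, possibly trivial, with trivial inertia group, such that the perfect closure of the residue field is isomorphic to $K^{\perf}$.
\end{enumerate}
\end{defi}

In characteristic $p$, the places $\phi^{p^m}$, $m\in\Z$, induce the same homomorphism; we say that they agree \emph{up to Frobenius}. A thickening of $K$ has Galois group $\G_K$. If $K$ has characteristic zero, its thickenings are the henselian fields with divisible value group and residue field $K$, such as $K((t^{\Q}))$.

\begin{theo}
\label{thm:main}
Let $K$ be a function field of dimension $\ge 2$ over an arbitrary field $k$, and let $F$ be an arbitrary field. Every isomorphism
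$$
\Psi\,:\,\G_K\ra\G_F
$$
is induced by a place $\phi$, unique up to Frobenius. Moreover:
\begin{enumerate}
\item The valuation of $F$ defined by $\phi$ is henselian, with trivial inertia group. Its residue field $F_0$ is a subfield of $K^{\perf}$, and the restriction $\G_K\ra\G_{F_0}$ is an isomorphism.
\item If $k$ has finite transcendence degree over its prime field, then $F_0^{\perf}=K^{\perf}$.
\end{enumerate}
\end{theo}

Conversely, a henselian field as in (1) has Galois group $\G_K$, so that the list is complete. The hypothesis in (2) is sharp.

\begin{theo}
\label{thm:sharp}
For a function field $K/k$ of dimension $\ge 2$, the following are equivalent:
\begin{enumerate}
\item every field $F$ with $\G_F\simeq\G_K$ is a thickening of $K$;
\item $k$ has finite transcendence degree over its prime field.
\end{enumerate}
\end{theo}

Thus $\Q(x,y)$, $\bar\Q(x,y)$ and $\mathbb F_p(x,y)$ are characterized among all fields by their Galois groups, up to thickening. For $\mathbb C(x,y)$ there are further solutions, and they all come from subfields of $\mathbb C(x,y)$.

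When the ground field is algebraically closed, one prime suffices.

\begin{theo}
\label{thm:ell}
Let $K$ be a function field of dimension $\ge2$ over an algebraically closed field $k$ of characteristic $\neq\ell$. Let $F$ be any field containing a primitive $\ell$-th root of unity, and let
$$
\Psi\,:\,\G_{K,\ell}\ra\G_{F,\ell}
$$
be an isomorphism. Then there is a place $\phi:F(\ell)\ra\bar K\cup\{\infty\}$ satisfying \eqref{eqn:equiv}, unique up to Frobenius. Its restriction to $F$ is $\ell$-henselian, with $\ell$-divisible value group and residue field $F_0\subset K^{\perf}$. If $k$ has finite transcendence degree over its prime field, then $F_0^{\perf}=K^{\perf}$.
\end{theo}

\begin{coro}
\label{coro:main}
Let $K$ be a function field of dimension $\ge2$, and $M$ a field.
\begin{enumerate}
\item Every injective homomorphism $\G_K\ra\G_M$ is induced by a place, unique up to Frobenius.
\item If $M$ is a function field of dimension $\ge 2$, every isomorphism $\G_K\ra\G_M$ is induced by an isomorphism $\bar M\ra\bar K$.
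\item If $K\subset M$, every section of $\G_M\ra\G_K$ is induced by a place which is the identity on $\bar K$ and maps $M$ to $K^{\perf}\cup\{\infty\}$.
\end{enumerate}
\end{coro}

\begin{rema}
The theorems fail for curves over algebraically closed fields, whose function fields have free Galois groups. We do not treat global fields or curves over number fields.
\end{rema}

\section{Background}
\label{sect:back}

By Artin and Schreier, the fields with Galois group $\G_{\mathbb R}$ are the real closed fields. The fields with the Galois group of a $p$-adic field are the $p$-adically closed fields, by work of Efrat \cite{efrat} and Koenigsmann \cite{k95}. Koenigsmann deduced from this the birational section conjecture over $p$-adic fields \cite{k05}; see also \cite{strommen}. We know of no earlier description of this kind for a Hilbertian field.

When both fields are function fields, much more is known. Pop treated finitely generated fields \cite{pop94}. Bogomolov proposed to recover function fields of dimension $\ge2$ over algebraically closed fields from the abelian-by-central quotient of $\G_{K,\ell}$ \cite{bog}. This was carried out over $\bar{\mathbb F}_p$ by Bogomolov--Tschinkel \cite{bt08}, \cite{bt11} and Pop \cite{pop12}, and recently over all algebraically closed fields by OpenAI \cite{oa1}, with a mod-$\ell$ version in \cite{oa2}. These results use a smaller group than we do, and they give Corollary~\ref{coro:main}(2) for the corresponding ground fields. Their proofs depend on the geometry of both fields, and we do not use them.

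On the dual side, Bogomolov and Tschinkel recovered field homomorphisms from the Milnor groups ${\rm K}^M_1$ and ${\rm K}^M_2$ \cite{bt09}; see \cite{cp} and \cite{topaz} for extensions, the latter to fields which need not be finitely generated. The section problem of Corollary~\ref{coro:main}(3) is one of the motivations of \cite{bt09}, and is studied further in \cite{brt}. These papers start from multiplicative groups. A Galois group gives only their completions, and \cite[Section 2]{bt09} isolates the passage from one to the other as the remaining problem.

In our setting, this problem takes the following form. An element $f\in F^*$ defines an $\ell$-adic divisor on every model of $K$, possibly with infinite support, and $F$ has no finiteness property that could bound it. We use the point $t=f$ on the Jacobian of the curve $y^n=t(1-t)$. This curve has good reduction at all relevant valuations, so the Kummer class of the point is unramified. The class vanishes on the zeros and poles of $f$, which forces them into a pencil (Sections~\ref{sect:pencils}--\ref{sect:kummer}). A comparison of three pencils then shows that the class of $f$ is a multiple of the class of a function. Addition is recovered from a functional equation (Section~\ref{sect:funct}).

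Several devices have precedents. Pencils are produced from Albanese maps in \cite{totaro} and \cite{bps}. Auxiliary abelian varieties are applied to birational sections in \cite{stix}. The reduction to torsion characters in Proposition~\ref{prop:contract} follows the proof of the hard Lefschetz theorem in \cite{esk}. Lemma~\ref{lemm:three} is a cohomological form of a lemma in \cite[Section 3]{bt09}. Derivations are used to recover addition in \cite{oa3}.

Apart from standard algebraic geometry, valuation theory and field arithmetic, we need two results.

\begin{theo}[\cite{enk}, \cite{en}; see also \cite{k03}]
\label{thm:local}
Let $M$ be a field containing a primitive $\ell$-th root of unity, with $M^*/M^{*\ell}$ infinite. Assume that $\G_{M,\ell}$ has a nontrivial closed abelian normal subgroup. Then $M$ has an $\ell$-henselian valuation of residue characteristic $\neq \ell$ whose value group is not $\ell$-divisible.
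\end{theo}

For a free $\Z_\ell$-module $\pi$ of finite rank, give $\Hom(\pi,\bar\Q_\ell^*)$ the Zariski topology defined by the ring $\Z_\ell[[\pi]]\otimes\bar\Q_\ell$.

\begin{theo}[{\cite[Theorem 3.4 and Lemma 3.1]{esk}}]
\label{thm:torsion}
Let $\gamma$ be an automorphism of $\pi$, semisimple on $\pi\otimes\Q_\ell$, whose eigenvalues all have the same absolute value $\neq1$ under an embedding $\bar\Q_\ell\subset\mathbb C$. Then characters of finite order are dense in every closed subset $S\subset \Hom(\pi,\bar\Q_\ell^*)$ with $\gamma(S)=S$.
\end{theo}

\section{Pencils}
\label{sect:pencils}

In Sections~\ref{sect:pencils}--\ref{sect:funct}, $k$ is algebraically closed of characteristic $\ne\ell$, and $K/k$ is a function field of dimension $d\ge2$. We fix a generator of $\Z_\ell(1)$.

A \emph{model} is a smooth projective variety $X$ over $k$ such that $k(X)\subset\bar K$ is a finite extension of $K$. By \cite{dejong}, we can choose $X$ so that $k(X)$ contains any given finite extension, and so that finitely many given rational maps to projective varieties are morphisms. A valuation of $K$ or $\bar K$ is \emph{divisorial} if it is trivial on $k$ and its residue field has transcendence degree $d-1$ over $k$.

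A \emph{pencil} is an algebraically closed subfield $E\subset\bar K$ of transcendence degree one over $k$. On a suitable model it is given by a \emph{fibration} $X\ra B$, i.e., a morphism with connected fibers onto a smooth projective curve with $k(B)=E\cap k(X)$. A divisor is \emph{vertical} if its components lie in fibers.

Put
$$
\rH:=\varinjlim_{K'}\Hom(\G_{K'},\Q_\ell),
$$
over the finite extensions $K'$ of $K$. The transition maps are injective. Kummer theory gives an embedding $u\mapsto[u]$ of the $\Q$-vector space $\bar K^*/k^*$ into $\rH$. For a pencil $E$, let $\rH(E)\subset\rH$ consist of the classes pulled back from $H^1(U,\Q_\ell)$, for smooth curves $U$ with $k(U)\subset E$.

For a divisorial valuation $v$ of $\bar K$, restriction to inertia gives a residue $\partial_v:\rH\ra\Q_\ell$, with $\partial_v[u]=v(u)$. A class $\alpha$ is \emph{ramified} at $v$ if $\partial_v\alpha\ne0$. It \emph{vanishes} at $v$ if it is trivial on an open subgroup of the decomposition group. The class $[u]$ vanishes at $v$ if and only if $u$ is a unit with residue in $k$.

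Suppose that $\alpha$ is defined over $k(X)$ and is ramified along finitely many prime divisors of $X$. By purity it comes from their complement, and by the Gysin sequence
$$
\dv(\alpha):=\sum_D\partial_D(\alpha)D
$$
is numerically trivial. If $\dv(\alpha)=0$, then $\alpha\in H^1(X,\Q_\ell)$, and $\alpha$ is unramified at every $v$.

We will use the following fact.
\begin{itemize}
\item[$(*)$] Let $Z\ra A$ be a morphism from a smooth variety to a semiabelian variety, and assume that differences of points of the image generate $A$. Then $H^1(A,\Q_\ell)\ra H^1(Z,\Q_\ell)$ is injective.
\end{itemize}
Indeed, the sum map $Z^n\ra A$ is dominant for large $n$, hence has open image on fundamental groups.

For divisors on a model we abbreviate $Z\cdot Z'\cdot L^{d-2}$ to $Z\cdot Z'$, where $L$ is ample. On finite covers we use the pullback of $L$.

\begin{lemm}
\label{lemm:hodge}
Let $D_1,\dots,D_r$ be prime divisors on a model $X$.
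\begin{enumerate}
\item If $\xi\in H^1(X,\bar\Q_\ell)$ vanishes at all $D_i$, then $\xi$ is pulled back along a morphism to an abelian variety which maps each $D_i$ to a point.
\item Suppose that a nonconstant morphism from $X$ to a projective variety maps each $D_i$ to a point, and that the $D_i$ are numerically dependent. Then its image is a curve.
\item A numerically trivial $\Q_\ell$-divisor which is vertical for a fibration is a linear combination of fibers.
\end{enumerate}
\end{lemm}

\begin{proof}
For (1), let $A_i\subset{\rm Alb}(X)$ be generated by differences of points of $D_i$. By $(*)$, applied to the smooth locus of $D_i$, the class $\xi$ kills the Tate module of $A_i$. So it comes from ${\rm Alb}(X)/\sum A_i$.

For (2), write a relation as $Z\equiv Z'$, with $Z,Z'$ nonzero, effective and without common components. Then $Z\cdot Z=Z\cdot Z'\ge0$. The pullback $N$ of an ample class has $N\cdot Z=0$. If the image had dimension $\ge2$, then $N\cdot N>0$, and the Hodge index theorem would give $Z\cdot L=0$, which is absurd.

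Part (3) is Zariski's lemma: the kernel of the intersection matrix of the components of a fiber is spanned by that fiber.
\end{proof}

We need a version of this lemma with twisted coefficients. Let $\Pi$ be the maximal pro-$\ell$ quotient of $\pi_1(X)$, and $\Pi_D\subset\Pi$ the image of a decomposition group of the prime divisor $D$.

\begin{prop}
\label{prop:contract}
Let $\chi:\Pi\ra\bar\Q_\ell^*$ be a character with torsion-free image, and let $c\in H^1(\Pi,\chi)$ be nonzero. Let $\Sigma$ be a numerically dependent set of prime divisors of $X$, such that $c$ restricts to zero on $\Pi_D$ for all $D\in\Sigma$. Then there are a connected finite \'etale cover $X_1\ra X$ and a fibration of $X_1$ for which the preimages of all $D\in\Sigma$ are vertical.
\end{prop}

\begin{proof}
Fix $D_1,\dots,D_r\in\Sigma$. Choose smooth projective alterations $Z_i\ra D_i$, and let $\Pi_i\subset\Pi_{D_i}$ be the image of $\pi_1(Z_i)$, an open subgroup. For a character $\eta$ of $\pi:=\Pi^{ab}/{\rm torsion}$, put
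$$
N(\eta):=\ker\Big(H^1(\Pi,\eta)\ra\prod_iH^1(\Pi_i,\eta)\Big).
$$
We have $N(\chi)\ne0$. We claim that $N(\eta)\neq0$ for some $\eta$ of finite order. We may assume that $\chi\ne1$.

Specialize $X$ and the maps $Z_i\ra X$ to a finite field $\mathbb F_q$ with good reduction, $\ell\nmid q$. This preserves the geometric pro-$\ell$ fundamental groups \cite[X]{sga}. After enlarging $q$, Frobenius gives an automorphism $\gamma$ of $\Pi$ taking each $\Pi_i$ to a conjugate. Since $\pi$ is the Tate module of the Albanese variety, $\gamma$ is semisimple on $\pi\otimes\Q_\ell$, with eigenvalues of absolute value $q^{1/2}$.

Let $W(\eta)$ be the space of tuples $(z,m_1,\dots,m_r)$, where $z$ is an $\eta$-cocycle on $\Pi$, $m_i\in\bar\Q_\ell$, and $z(g)=(\eta(g)-1)m_i$ for $g\in\Pi_i$. A cocycle is determined by its values on a finite set of generators. By Fox calculus, $W(\eta)$ is therefore the solution space of a linear system with coefficients in $\Z_\ell[[\pi]]$, evaluated at $\eta$. So $\dim W(\eta)$ is upper semicontinuous. For $\eta\ne1$,
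$$
\dim W(\eta)=\dim N(\eta)+1+\#\{i\mid\eta(\Pi_i)=1\}.
$$
Put $I:=\{i\mid\chi(\Pi_i)=1\}$. The set
$$
S:=\{\eta\mid \eta(\Pi_i)=1\text{ for } i\in I,\ \ \dim W(\eta)\ge\#I+2\}
$$
is closed and $\gamma$-stable. The conditions $\eta\ne1$ and $\eta(\Pi_i)\ne1$ for $i\notin I$ define an open subset of $S$, which contains $\chi$ and on which $N(\eta)\ne0$. The claim follows from Theorem~\ref{thm:torsion}.

Let $X'\ra X$ be the cover defined by $\ker\eta$. A nonzero element of $N(\eta)$ restricts to a nonzero class in $H^1(X',\bar\Q_\ell)$, which vanishes at every component of the preimage of every $D_i$. If the $D_i$ are numerically dependent, Lemma~\ref{lemm:hodge}(1),(2) and Stein factorization give a fibration of $X'$ for which these components are vertical.

Now fix a finite dependent subset $\Sigma_0\subset\Sigma$, with a relation $Z\equiv Z'$ as in the previous proof. For $D\in\Sigma$, apply the above to $\Sigma_0\cup\{D\}$. By Lemma~\ref{lemm:hodge}(3), the pullback of $Z$ is a positive combination of fibers, so $Z\cdot D=0$. Let $X_1$ be the cover obtained from $\Sigma_0$. The pullback of $Z$ to $X_1$ is again a positive combination of fibers. Since $Z\cdot D=0$, the preimage of $D$ is vertical.
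\end{proof}

\begin{lemm}
\label{lemm:three}
Let $E_1,E_2,E_3$ be distinct pencils.
\begin{enumerate}
\item $\rH(E_1)\cap\rH(E_2)=0$.
\item Let $\alpha_i\in\rH(E_i)$ satisfy $\alpha_1+\alpha_2+\alpha_3=0$, with $\alpha_1$ ramified somewhere. Then $\alpha_i=\lambda[u_i]$, for some $\lambda\in\Q_\ell^*$ and $u_i\in E_i^*$. Every triple in $\prod\rH(E_i)$ with sum zero is a multiple of $(\alpha_1,\alpha_2,\alpha_3)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Choose smooth curves $U_i$, with $k(U_i)\subset E_i$, on which the classes in question are defined, and an open subset $Z$ of a model mapping to all $U_i$. The maps $Z\ra U_i\times U_j$, $i\neq j$, are dominant, hence injective on $H^1$. This gives (1).

Let $J_i$ be the semiabelian generalized Jacobian of $U_i$, so that $H^1(J_i,\Q_\ell)=H^1(U_i,\Q_\ell)$. Let $A$ be the quotient of $J_1\times J_2\times J_3$ by the subgroup generated by differences of points in the image of $Z$. By $(*)$, every triple with sum zero is pulled back from $H^1(A,\Q_\ell)$, along the maps $u_i:U_i\ra A$. The sum of the $u_i$ is constant on $Z$.

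Let $\Gamma_i$ be the closure of $u_i(U_i)$. By dominance, the sum of any two of the $\Gamma_i$ is dense in a translate of the negative of the third. Since $\alpha_1\ne0$, $\Gamma_1$ is a curve, and hence all three are curves. The irreducible curve $\Gamma_1+y$ is then independent of $y\in\Gamma_2$. Thus $\Gamma_1$ has a one-dimensional stabilizer, and all $\Gamma_i$ are cosets of its identity component. Their differences generate $A$, so $\dim A=1$. If $A$ were an elliptic curve, $\alpha_1$ would be unramified. Hence $A\simeq\Gm$, and (2) follows.
\end{proof}

\section{Valuations}
\label{sect:val}

In Sections~\ref{sect:val}--\ref{sect:funct}, $F$ is a field containing a primitive $\ell$-th root of unity, and we are given an identification
$$
\G:=\G_{K,\ell}=\G_{F,\ell}.
$$
Let $\V$ be the set of divisorial valuations of $K$, normalized to have value group $\Z$. For $v\in\V$, choose an extension to $\bar K$, and let $\I_v\subset\D_v\subset\G$ be the inertia and decomposition groups. The subgroup $\I_v\simeq\Z_\ell$ is a direct factor of $\D_v$, split off by the class of a uniformizer. The quotient $\D_v/\I_v$ is the pro-$\ell$ Galois group of the residue field. Let $\tau_v$ be the generator of $\I_v$ with $[u](\tau_v)=v(u)$ for $u\in K^*$.

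\begin{lemm}
\label{lemm:normal}
If $M/k$ is a function field of dimension $\ge1$, then $\G_{M,\ell}$ has no nontrivial closed abelian normal subgroup.
\end{lemm}

\begin{proof}
Otherwise, take the valuation of Theorem~\ref{thm:local} and a nonconstant $t$ in its maximal ideal. Then $1-\zeta t$ is an $\ell$-th power for every root of unity $\zeta$. But for all but finitely many $\zeta$, the multiplicities of its zeros on a normal projective variety with function field $M$ are powers of the characteristic exponent.
\end{proof}

\begin{lemm}
\label{lemm:wv}
For each $v\in\V$, there is a valuation $w_v$ of $F(\ell)$, of residue characteristic $\ne\ell$, whose decomposition group contains $\D_v$ and whose inertia group contains $\I_v$. The group $\D_v$ fixes $\mu_{\ell^\infty}\subset F(\ell)$.
\end{lemm}

\begin{proof}
Apply Theorem~\ref{thm:local} to the fixed field $M\subset F(\ell)$ of $\D_v$, and let $w_v$ be the unique extension of the resulting valuation. Its inertia group $\I\subset\D_v$ is a nontrivial torsion-free abelian normal subgroup, on which $\D_v$ acts by the cyclotomic character. By Lemma~\ref{lemm:normal}, $\I\subset\I_v$. Hence $\I$ is central, and $\D_v$ fixes $\mu_{\ell^\infty}$.

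The group $\D_v/\I$ is the pro-$\ell$ Galois group of the residue field of $M$. That field contains $\mu_{\ell^\infty}$, so the abelianization is torsion-free, by Kummer theory. Since the finite group $\I_v/\I$ is a direct factor, $\I=\I_v$.
\end{proof}

\begin{lemm}
\label{lemm:ultra}
There is a nonprincipal ultrafilter on $\V$ such that
\begin{enumerate}
\item each nonzero character $\G\ra\Z/\ell$ is nonzero on $\D_v$, for almost all $v$;
\item for each pencil $E$, almost every $v$ has all its extensions to $\bar K$ trivial on $E$.
\end{enumerate}
\end{lemm}

\begin{proof}
It suffices to satisfy finitely many such conditions by infinitely many $v$. Choose a finite extension $K'/K$ containing the cyclic extensions in question and a nonconstant element $t_j$ of each pencil. Take a normal projective variety with function field $K$, and its normalization in $K'$. By Bertini's theorem \cite[Th\'eor\`eme 6.3]{jou}, a general hyperplane section has irreducible preimage. Each $t_j$ is nonconstant on this preimage, since the latter meets two given fibers of $t_j$ outside the indeterminacy locus. The valuations of these hyperplane sections have the required properties.
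\end{proof}

From now on, ``almost all'' refers to this ultrafilter. By Lemmas~\ref{lemm:wv} and \ref{lemm:ultra}(1), $\mu_{\ell^\infty}\subset F$. Choosing a generator of $\Z_\ell(1)$ for $F$, we obtain the Kummer map
$$
\kappa\,:\,F^*\ra\Hom(\G,\Z_\ell)\subset\rH .
$$
Put $\partial_v(x):=\partial_v\kappa(x)=\kappa(x)(\tau_v)$. Whether $\kappa(x)$ is ramified or vanishes at $v$ does not depend on the extension of $v$ to $\bar K$. Lemma~\ref{lemm:wv} gives
\begin{equation}
\label{eqn:local}
\begin{aligned}
w_v(x)=0&\ \Rightarrow\ \partial_v(x)=0,\\
w_v(1-x)>0&\ \Rightarrow\ \kappa(x)\text{ vanishes at }v.
\end{aligned}
\end{equation}
If $w_v(1-x)<0$, then $x/(1-x)$ is a unit, so that $\partial_v(x)=\partial_v(1-x)$. Hence
\begin{equation}
\label{eqn:stein}
\partial_v(x)=0,\quad\partial_v(1-x)\ne0\ \Rightarrow\ \kappa(x)\text{ vanishes at }v.
\end{equation}

\begin{lemm}
\label{lemm:approx}
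Let $v_1,\dots,v_n\in\V$ be distinct, $n\ge 2$, and let $(\cO_i,\m_i)$ be the valuation ring of $w_{v_i}$ in $F$. There are $\varpi_i\in\m_i$, with $\partial_{v_i}(\varpi_i)\in\Z_\ell^*$, such that the map
$$
R:=\bigcap_i\cO_i\ra\prod_i\cO_i/\varpi_i^2\cO_i
$$
is surjective.
\end{lemm}

\begin{proof}
We first show that, for $v\ne v'$, there is a $w_{v'}$-unit $y\in F$ with $\partial_v(y)\in\Z_\ell^*$. The inertia group $\I'\subset\G$ of $w_{v'}$ is abelian and torsion-free. Its image in $\Hom(F^*,\Z/\ell)$ is the annihilator of the $w_{v'}$-units. If there were no such $y$, some $\tau\in\I'$ would agree with $\tau_v$ on all characters $\G\ra\Z/\ell$. Choose $u\in K$ with $v(u)=v'(1-u)=1$. Modulo $\ell$, the characters $[u],[1-u]$ are dual to $\tau,\tau_{v'}$. So $\tau,\tau_{v'}$ generate a subgroup $\Z_\ell^2\subset\I'$ on which $[u]\cup[1-u]\ne0$ modulo $\ell$. This contradicts the Steinberg relation.

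For $i\ne j$ we thus find $y_{ij}\in\m_i\cap\cO_j^*$ with $\partial_{v_i}(y_{ij})\in\Z_\ell^*$. In particular, the $\cO_i$ are pairwise incomparable. Therefore the maximal ideals of $R$ are the $\m_i\cap R$, with localizations $\cO_i$ \cite[Section 3.2]{ep}. Let $\varpi_i$ be one of the $y_{ij}$ with least value in $\cO_i$, and put $\mathfrak a_i:=R\cap\varpi_i^2\cO_i$. For $j\ne i$, there is an $s\in R\setminus\m_j$ with $sy_{ij}^2\in R\setminus\m_j$, and this product lies in $\mathfrak a_i$. So $\m_i\cap R$ is the only maximal ideal containing $\mathfrak a_i$, and $R/\mathfrak a_i=\cO_i/\varpi_i^2\cO_i$. The Chinese remainder theorem concludes the proof.
\end{proof}

The set
$$
\cO:=\{x\in F\mid w_v(x)\ge0\text{ for almost all }v\}
$$
is a valuation ring of $F$. Let $\m$ be its maximal ideal, and $F_0$ its residue field. By \eqref{eqn:local} and Lemma~\ref{lemm:ultra}(1),
\begin{equation}
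\label{eqn:principal}
\kappa(1+\m)=0.
\end{equation}

\begin{defi}
An element $f\in F\setminus\{0,1\}$ is \emph{rich} if there are $v,v'\in\V$ with
$$
w_v(f)>0,\quad \partial_v(f)\in\Z_\ell^*,\qquad w_{v'}(1-f)>0,\quad \partial_{v'}(1-f)\in\Z_\ell^*.
$$
\end{defi}

If $f$ is rich, then so is $1-f$, and the classes of $f$, $1-f$ and $f/(1-f)$ are nonzero. By \eqref{eqn:principal}, it follows that $f,1-f\in\cO^*$. By Lemma~\ref{lemm:approx}, there are rich elements with prescribed residues at finitely many $w_v$.

\begin{lemm}
\label{lemm:supply}
Let $f_0=1$ and $f_1,\dots,f_n\in\cO^*$, and fix finitely many pencils. There are a $g\in F$ and a divisorial valuation, trivial on these pencils, such that every $f_ig$ is rich and every $\kappa(f_ig)$ is ramified at this valuation.
\end{lemm}

\begin{proof}
Choose distinct $v_0,\dots,v_{n+1}$, trivial on the pencils, such that the $f_i$ are units for all $w_{v_j}$. Choose $g$ with $f_ig\equiv1-\varpi_i$ modulo $\varpi_i^2\cO_i$ for $i\le n$, and $g\equiv\varpi_{n+1}$ modulo $\varpi_{n+1}^2\cO_{n+1}$. The required valuation is $v_{n+1}$.
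\end{proof}

\section{Kummer classes}
\label{sect:kummer}

In this section we show that the classes of units of $\cO$ are, up to one common scalar, classes of algebraic functions.

\begin{lemm}
\label{lemm:jac}
For each rich $f$, there is a pencil $E_f$ such that $\kappa(f)$ and $\kappa(1-f)$ are unramified at all divisorial valuations trivial on $E_f$.
\end{lemm}

\begin{proof}
Put $n=\ell$ if $\ell$ is odd, and $n=4$ if $\ell=2$. Let $Y$ be the smooth projective curve
$$
y^n=t(1-t),
$$
of genus $(\ell-1)/2$, resp.\ $1$. It is a tame cover of $\mathbb P^1$ branched over $0,1,\infty$, and has good reduction away from $\ell$. Let $P_0,P_1$ be the points over $t=0,1$. The automorphism $\theta:y\mapsto\zeta_\ell y$ fixes all points over $0,1,\infty$, and the quotient by $\theta$ is rational.

Let $J$ be the Jacobian of $Y$, and $T$ its $\ell$-adic Tate module. The automorphism $y\mapsto\zeta_ny$ makes $T$ a free $\Z_\ell[\zeta_n]$-module of rank one. So $\G_F$ acts on $T$ by a character $\chi$. The kernel of $1-\zeta_n$ on $J$ is generated by the rational point $[P_1-P_0]$. Hence $\chi$ has pro-$\ell$ image and factors through $\G$. It need not be trivial, since we know nothing about the algebraic numbers in $F$.

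Let $F'=F(y)\subset F(\ell)$, where $y^n=f(1-f)$, and let $\G'\subset\G$ be the corresponding open subgroup. Put $P:=(f,y)\in Y(F')$. The $\ell$-power division points of $[P-P_0]$ generate a pro-$\ell$ extension of $F'$. They define a cocycle $\G'\ra T$, with class
$$
c\in H^1(\G',T\otimes\Q_\ell).
$$
Let $w$ be any conjugate of any $w_v$. We claim:
\begin{itemize}
\item[(a)] $\chi$ and the cocycle are trivial on the inertia group of $w$ in $\G'$;
\item[(b)] if $w(f)\ne0$ or $w(1-f)\ne0$, then $c$ restricts to zero on the decomposition group of $w$ in $\G'$;
\item[(c)] $c\ne0$.
\end{itemize}

Over the valuation ring of $w$, $J$ is an abelian scheme, every point extends to a section, and multiplication by $\ell$ is finite \'etale. This gives (a).

In case (b), $P$ reduces to a point over $0$, $1$ or $\infty$. So $(1-\theta)[P-P_0]=[P-\theta P]$ reduces to zero. Its division points which reduce to zero form a compatible system, fixed by the decomposition group. Since $1-\theta$ is invertible on $T\otimes\Q_\ell$, we get (b).

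Suppose that $c=0$. The cocycle is then trivial on $\G'':=\G'\cap\ker\chi$, so $[P-P_0]\in\ell J(F'')$, where $F''$ is the fixed field of $\G''$. The divisor of $1-t$ is divisible by $\ell$. By Weil reciprocity, evaluation of $1-t$ defines a homomorphism $J(F'')\ra F''^*/F''^{*\ell}$, which sends $[P-P_0]$ to $1-f$. Thus $\kappa(1-f)$ is zero modulo $\ell$ on $\G''$. On the other hand, take $v,v'$ as in the definition of a rich element, and $a\in\Z_\ell$ with $a\,\partial_v(f)+\partial_{v'}(1-f)=0$. The element $\tau_v^a\tau_{v'}$ is killed by $\kappa(f(1-f))$. It is also killed by $\chi$, by good reduction, and so lies in $\G''$. The value of $\kappa(1-f)$ on it is the unit $\partial_{v'}(1-f)$. This contradiction proves (c).

We now pass to $K$. Choose a model $X$ such that $\G_{k(X)}$ maps into $\G'$ and has torsion-free image under $\chi$. Its image in $\G'$ is open, so $c$ remains nonzero. By (a) and purity, $\chi$ and $c$ come from the pro-$\ell$ fundamental group $\Pi$ of $X$.

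Let $\Sigma$ be the set of prime divisors of $X$ at which $\kappa(f)$ or $\kappa(1-f)$ is ramified. By \eqref{eqn:local} and (b), $c$ restricts to zero on $\Pi_D$ for $D\in\Sigma$. If $\Sigma$ is infinite, it is numerically dependent, since the N\'eron--Severi group has finite rank. If it is finite, then $\dv(\kappa(f))$ is a numerical relation, nonzero because $\kappa(f)$ is ramified at $v$.

Let $E_f$ be the pencil of the fibration $X_1\ra B$ given by Proposition~\ref{prop:contract}. By purity, both classes come from the fundamental group of the generic fiber. Every valuation trivial on $E_f$ has a center on this fiber.
\end{proof}

\begin{lemm}
\label{lemm:base}
If $f$ is rich, then $\kappa(f)\in\rH(E_f)$.
\end{lemm}

\begin{proof}
Put $\alpha:=\kappa(f)$ and $\beta:=\kappa(1-f)$. By Lemma~\ref{lemm:supply}, there is a $g$ such that $g$, $fg$ and $(1-f)g$ are rich, and their pencils are different from $E_f$. Choose a model $X$ on which all these pencils are fibrations. Since $\alpha=\kappa(fg)-\kappa(g)$, a prime divisor at which $\alpha$ is ramified is vertical for $E_f$ and for one of $E_g,E_{fg}$. Only finitely many prime divisors are vertical for two distinct pencils. So $\dv(\alpha)$ is finite, and similarly $\dv(\beta)$ is finite.

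Let $X\ra B$ be the fibration of $E_f$, with fibers $X_b$. By Lemma~\ref{lemm:hodge}(3),
$$
\dv(\alpha)=\sum m_bX_b,\qquad\dv(\beta)=\sum n_bX_b,
$$
and numerical triviality gives $\sum m_b=\sum n_b=0$. Hence
$$
\alpha=\alpha_0+\alpha_1,\qquad\beta=\beta_0+\beta_1,
$$
where $\alpha_0,\beta_0$ come from an open subset of $B$, with residues $m_b,n_b$, and $\alpha_1,\beta_1\in H^1(X,\Q_\ell)$.

Since $f$ is rich, there is a valuation at which $\beta$ is ramified and $\alpha$ is not. Its center on $B$ is a closed point $b$ with $m_b=0$ and $n_b\ne0$. By \eqref{eqn:stein}, $\alpha$ vanishes at every component of $X_b$. So does $\alpha_0$, which is unramified at $b$, and therefore so does $\alpha_1$. By Lemma~\ref{lemm:hodge}(1), $\alpha_1$ is pulled back along a morphism contracting $X_b$. All fibers are numerically equivalent, so this morphism contracts every fiber and factors through $B$. Thus $\alpha_1\in\rH(E_f)$.
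\end{proof}

\begin{prop}
\label{prop:psi}
There are a $\lambda\in\Q_\ell^*$ and a homomorphism
$$
\psi\,:\,F_0^*\ra\bar K^*/k^*
$$
such that $\kappa(x)=\lambda[\psi(x)]$ for all $x\in\cO^*$.
\end{prop}

\begin{proof}
Let $f,f'$ be rich. By Lemma~\ref{lemm:supply}, there is a $g$ such that $g$, $fg$ and $f'g$ are rich, with pencils different from $E_f$ and $E_{f'}$. We have $E_g\ne E_{fg}$, since otherwise $\kappa(f)\in\rH(E_f)\cap\rH(E_g)=0$. By Lemma~\ref{lemm:three}(2), $\kappa(f)$ and $\kappa(g)$ lie in the same $\Q$-subspace $\lambda[\bar K^*]\subset\rH$. Similarly, $\kappa(f')$ and $\kappa(g)$ lie in some $\lambda'[\bar K^*]$. Taking a nonzero residue of $\kappa(g)$ shows that $\lambda/\lambda'\in\Q$, so these subspaces coincide.

Thus one $\lambda$ serves for all rich elements. By Lemma~\ref{lemm:supply}, every element of $\cO^*$ is a quotient of two rich elements. It remains to apply \eqref{eqn:principal}.
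\end{proof}

\section{Functional equations}
\label{sect:funct}

We use the same symbol for $\psi(x)$ and for a representative in $\bar K^*$. Call $x\in F_0^*$ \emph{constant} if $\psi(x)\in k^*$, and \emph{variable} otherwise. For variable $x$, let $E_x$ be the pencil containing $\psi(x)$. Two variable elements are \emph{independent} if their pencils are different. Lemma~\ref{lemm:supply} implies:
\begin{itemize}
\item[$(**)$] Given $x_1,\dots,x_n\in F_0^*$ and finitely many pencils, there is a $y$ such that $y$ and all $x_iy$ are variable, with pencils different from the given ones.
\end{itemize}

\begin{lemm}
\label{lemm:curve}
If $x$ is variable, then $1-x$ is variable and $E_{1-x}=E_x$. The curve $C_x\subset\Gm^2$ over $k$ with generic point $(\psi(x),\psi(1-x))$ is independent of $x$, up to translation. Both its projections to $\Gm$ are separable.
\end{lemm}

\begin{proof}
Suppose that $\psi(1-x)\notin E_x$. Then there is a divisorial valuation for which $\psi(1-x)$ has nonzero value, while $\psi(x)$ is a unit with transcendental residue. This contradicts \eqref{eqn:stein}. So $\psi(1-x)\in E_x$, and $C_x$ is a curve.

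Let $x,y$ be variable, and lift them to $\cO^*$. Choose $v\in\V$, trivial on $E_x$, such that $x$ and $1-x$ are $w_v$-units. Choose $v'\ne v$ with the same properties for $y$. Let $z$ be a rich element with the same residue as $x$ at $w_v$, and the same residue as $y$ at $w_{v'}$. By \eqref{eqn:local}, the elements
$$
\psi(z)/\psi(x),\qquad\psi(1-z)/\psi(1-x)
$$
are $v$-units with residues in $k$. In particular, $\psi(z)$ has transcendental residue, so $v$ is trivial on $E_z$. The residue map is thus injective on both $E_x$ and $E_z$, and $C_x$ is a translate of $C_z$. The same holds for $C_y$. Since $z$ is rich, both coordinates are nonconstant on $C_z$, hence on $C_x$.

At least one projection of $C_x$ is separable. The transpose of $C_x$ is $C_{1-x}$, which is a translate of $C_x$. So both are separable.
\end{proof}

For variable $x$, define $\rho(x)\in k(C_x)^*\subset E_x^*$ by the following identity of differentials on $C_x$:
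\begin{equation}
\label{eqn:rho}
\dlog\psi(1-x)=\rho(x)\,\dlog\psi(x).
\end{equation}
Since $\psi(-1)\in k^*$, we have $\rho(1/x)=1-\rho(x)$, so that $\rho(x)\ne1$. Also $\rho(1-x)=1/\rho(x)$. Put
$$
\phi(x):=\frac{\rho(x)}{\rho(x)-1}\in E_x\setminus\{0,1\}.
$$
Then
\begin{equation}
\label{eqn:s3}
\phi(1-x)=1-\phi(x),\qquad\phi(1/x)=1/\phi(x).
\end{equation}

\begin{lemm}
\label{lemm:pentagon}
If $x,y$ are independent, then $\phi(x/y)=\phi(x)/\phi(y)$.
\end{lemm}

\begin{proof}
Let $M\subset\bar K$ be the separable closure of $k(\psi(x),\psi(y))$. By Lemma~\ref{lemm:curve}, if $z$ is variable and $\psi(z)\in M$, then $\psi(1-z)\in M$. Write $\omega(z):=\dlog\psi(z)\in\Omega^1_{M/k}$. The forms $a:=\omega(x)$ and $b:=\omega(y)$ are linearly independent over $M$.

Put $X=\phi(x)$, $Y=\phi(y)$ and $Z=\phi(x/y)$. By \eqref{eqn:rho},
$$
\omega(1-x)=-\frac{Xa}{1-X},\qquad\omega(1-y)=-\frac{Yb}{1-Y},
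$$
$$
\omega(y-x)=b-\frac{Z(a-b)}{1-Z}=\frac{b-Za}{1-Z}.
$$
The element $t:=(1-y)/(1-x)$ is variable, and $1-t=(y-x)/(1-x)$. Hence
$$
\omega(t)=\frac{X}{1-X}\,a-\frac{Y}{1-Y}\,b,
$$
$$
\omega(1-t)=\Big(\frac{X}{1-X}-\frac{Z}{1-Z}\Big)a+\frac1{1-Z}\,b.
$$
These forms are proportional, by \eqref{eqn:rho}. Their determinant is
$$
\frac{X-YZ}{(1-X)(1-Y)(1-Z)},
$$
so $X=YZ$.
\end{proof}

\begin{lemm}
\label{lemm:field}
The map $\phi$ extends to a field embedding $F_0\ra\bar K$. There is an $r\in\Q_\ell^*$ with $[\phi(x)]=r[\psi(x)]$ for all $x\in F_0^*$.
\end{lemm}

\begin{proof}
Let $c$ be constant. For independent $y,y'$, Lemma~\ref{lemm:pentagon} gives
$$
\phi(cy)/\phi(cy')=\phi(y/y')=\phi(y)/\phi(y').
$$
By $(**)$, the element $\phi(c):=\phi(cy)/\phi(y)$ is the same for all variable $y$. It lies in $E_y\cap E_{y'}=k$.

We now have $\phi(xy)=\phi(x)\phi(y)$ whenever $y$ is variable and $x$ is constant or independent of $y$. For arbitrary $x,x'\in F_0^*$, choose $y$ by $(**)$ so that $y$ and $x'y$ are variable and independent of the variable elements among $x,x',xx'$. Then
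$$
\phi(xx')\phi(y)=\phi(xx'y)=\phi(x)\phi(x'y)=\phi(x)\phi(x')\phi(y).
$$
So $\phi$ is multiplicative.

By \eqref{eqn:s3}, $\phi(y-x)=\phi(y)-\phi(x)$ whenever $x/y$ is variable. Let $c\ne1$ be constant and $z$ variable. By Lemma~\ref{lemm:curve}, $1-c$ is constant, and
$$
\frac{c-z}{1-z}=1-\frac{1-c}{1-z}
$$
is variable. Hence
$$
\phi(1-c)=\phi(1-z)-\phi(c-z)=1-\phi(c).
$$
With $\phi(0):=0$, the multiplicative map $\phi$ satisfies $\phi(1-x)=1-\phi(x)$ for all $x$. It is therefore a homomorphism of fields.

If $\phi(x)\in k$ for one variable $x$, then the ratio of the two invariant differentials on $C_x$ is constant. By Lemma~\ref{lemm:curve}, $\phi$ would take the same value on all variable elements, contradicting injectivity. So $\phi(x)\in E_x\setminus k$.

For independent $x,y$, apply Lemma~\ref{lemm:three}(2) to the pencils $E_x,E_y,E_{xy}$. It gives an $r\in\Q_\ell^*$ with $[\phi(x)]=r[\psi(x)]$ and $[\phi(y)]=r[\psi(y)]$. By $(**)$, $r$ is the same for all variable elements. On constant elements, both sides vanish.
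\end{proof}

Call a place $\phi:F\ra\bar K\cup\{\infty\}$ \emph{compatible, with constant $\lambda\in\Q_\ell^*$}, if
$$
\kappa(x)=\lambda[\phi(x)]\quad\text{whenever }\phi(x)\ne0,\infty .
$$
Let $p$ be the characteristic exponent of $k$. We collect what has been proved.

\begin{theo}
\label{thm:kummer}
In the setting of Section~\ref{sect:val}:
\begin{enumerate}
\item There is a compatible place $\phi$.
\item If $\phi_1,\phi_2$ are compatible, with constants $\lambda_1,\lambda_2$, then $\phi_2=\phi_1^q$ and $\lambda_1=q\lambda_2$, for some $q\in p^{\Z}$.
\item If $v,v'$ are divisorial valuations of $\bar K$ which are inequivalent on $K$, then $\phi$ takes a value $u\in\bar K^*$ with $v(u)\ne0=v'(u)$.
\end{enumerate}
\end{theo}

\begin{proof}
Part (1) follows from Proposition~\ref{prop:psi} and Lemma~\ref{lemm:field}. For (3), Lemma~\ref{lemm:approx} gives a rich $x$ with $\partial_v(x)\ne0=\partial_{v'}(x)$; take $u=\phi(x)$.

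For (2), let $\phi$ be any compatible place and assume that $\kappa(x)\ne0$. If $\phi(x)=0$, then $\kappa(1-x)=0$. If $\phi(x)=\infty$, then $\kappa(1-x)=\kappa(x)\neq 0$. Otherwise $\phi(x)\notin k$, and $\kappa(1-x)\ne0$. So the condition $\phi(x)=0$ is determined by $\kappa$. The same case distinction shows that a rich element $f$ is a unit for $\phi$. If $\kappa(x)=0$, we can apply the criterion to $xf$. Hence $\phi_1$ and $\phi_2$ have the same valuation ring.

Let $x$ be a unit with $\kappa(x)\ne0$, and put $u:=\phi_1(x)$ and $r:=\lambda_1/\lambda_2$. Then $[\phi_2(x)]=r[u]$, and residues show that $r\in\Q$. Replacing $\phi_1$ by a Frobenius twist, we may assume that $r=a/b$, with $b>0$ and $a,b$ prime to $p$. Choose $s$ with $s^b=u$. Then $\phi_2(x)=cs^a$, and the relation for $1-x$ reads
$$
(1-cs^a)^b=c'(1-s^b)^a,\qquad c,c'\in k^*.
$$
Comparing orders at points $s\in k^*$ gives $a=b$. Thus $\phi_2(x)=cu$, and $1-cu$ is proportional to $1-u$. So $c=1$. Units with $\kappa(x)\neq0$ generate the group of units, hence $\phi_1=\phi_2$.
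\end{proof}

\section{Reconstruction}
\label{sect:recon}

We prove Theorems~\ref{thm:main} and \ref{thm:ell} together.

For Theorem~\ref{thm:ell}, put $\tilde F:=F(\ell)$ and $\Delta:=\G_{K,\ell}$. For an open subgroup $N\subset\Delta$, let $K_N\subset K(\ell)$ and $F_N\subset\tilde F$ be the fixed fields of $N$ and $\Psi(N)$.

For Theorem~\ref{thm:main}, choose $\ell$ different from both characteristics, and put $\tilde F:=\bar F$. Let $\Delta\subset\G_K$ be the normal subgroup of those $\sigma$ which fix $\bar k$ and for which $\Psi(\sigma)$ fixes $\mu_\ell$. For an open subgroup $N\subset\Delta$, let $K_N$ be the corresponding finite separable extension of $K\bar k$, and $F_N\subset\tilde F$ the fixed field of $\Psi(N)$.

In both cases, each pair $(K_N,F_N)$ is in the setting of Section~\ref{sect:val}, over the ground field $\bar k$. The fields $F_N$ exhaust $\tilde F$, and their Kummer maps combine to a map $\kappa:\tilde F^*\ra\rH$.

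\medskip
\noindent{\em Step 1. Existence and uniqueness.}
By Theorem~\ref{thm:kummer}, each $F_N$ has a compatible place, whose restriction to $F_\Delta$ is compatible as well. After Frobenius twists, all these places have the same constant $\lambda$. By uniqueness, they glue to a compatible place $\phi$ of $\tilde F$.

Let $\epsilon_K$ and $\epsilon_F$ be the $\ell$-adic cyclotomic characters of $\G_K$ for its actions on $\bar K$ and, through $\Psi$, on $\tilde F$. For $\sigma\in\G_K$, the place $\sigma^{-1}\circ\phi\circ\Psi(\sigma)$ is compatible, with constant $\lambda\,\epsilon_K(\sigma)/\epsilon_F(\sigma)$. By Theorem~\ref{thm:kummer}(2), the continuous character $\epsilon_K/\epsilon_F$ takes values in $p^{\Z}$. Its image is compact and countable, hence finite, hence trivial. So the two places have the same constant and are equal. This is \eqref{eqn:equiv}.

Conversely, a place satisfying \eqref{eqn:equiv} maps $\ell$-power roots of a unit equivariantly to roots of its value, and is bijective on $\mu_{\ell^\infty}$. It is therefore compatible, and unique up to Frobenius.

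\medskip
\noindent{\em Step 2. The valuation.}
By \eqref{eqn:equiv}, the valuation ring of $\phi$ is Galois-stable. So its restriction to $F$ is henselian, resp.\ $\ell$-henselian. The residue field $F_0$ is fixed by $\G_K$, hence lies in $K^{\perf}$. The restriction map from the Galois group of $K$ to that of $F_0$ is $\Psi$ followed by the quotient by the inertia group $\I$.

In the pro-$\ell$ case, $\I$ is abelian and normal. It is trivial by Lemma~\ref{lemm:normal}, so the value group is $\ell$-divisible.

In the other case, $\I$ is a prosolvable normal subgroup of $\G_K$, and $K$ is Hilbertian. By Weissauer's theorem \cite[Theorem 13.9.1]{fj}, a proper finite separable extension of a Galois extension of a Hilbertian field is Hilbertian. If $\I\ne1$, a proper open subgroup of $\I$ would thus have the symmetric group $S_5$ as a quotient. So $\I=1$.

\medskip
\noindent{\em Step 3. Finite transcendence degree.}
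Assume that $k$ has finite transcendence degree over its prime field. We first treat the pair $(K_\Delta,F_\Delta)$; that is, we assume that $k=\bar k$ and $\mu_{\ell^\infty}\subset F_0$.

Suppose that $F_0^{\perf}\ne K^{\perf}$. Then some automorphism $\sigma$ of $\bar K$ fixes $F_0$ but not $K$. The field $\sigma(k)$ does not contain $K$, having smaller transcendence degree. An infinite field is not a finite union of proper subfields, so there is an $s\in K$ with
$$
s\notin k,\qquad s\notin\sigma(k),\qquad\sigma(s)\ne s.
$$

Let $k_0$ be the algebraic closure of the prime field, and $t_1,\dots,t_e$ a transcendence basis of $k/k_0$. Choose a smooth variety $Z$ over $k_0$ whose function field has algebraic closure $\bar K$, on which $s,\sigma(s),t_i,\sigma(t_i)$ are regular and $\sigma(s)-s$ is invertible. The two maps $Z\ra\mathbb A^{e+1}$ given by $(s,t_i)$ and $(s,\sigma(t_i))$ are dominant. Shrinking $Z$, we may assume that they are flat.

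Choose $\zeta\in\mu_{\ell^\infty}$ such that $\{s=\zeta\}$ is nonempty, and extend the valuation of one of its components to a valuation $v$ of $\bar K$. By flatness, $v$ is trivial on $k$ and on $\sigma(k)$. Its residue field has transcendence degree one less than $\bar K$. So $v$ and $v':=v\circ\sigma$ are both divisorial over $k$. They are inequivalent on $K$, since
$$
v(s-\zeta)>0,\qquad v'(s-\zeta)=v(\sigma(s)-\zeta)=0.
$$
But they agree on $F_0$. This contradicts Theorem~\ref{thm:kummer}(3), and proves Theorem~\ref{thm:ell}.

In the setting of Theorem~\ref{thm:main}, we have shown that $\phi$ takes every value in $\bar K$. So $\bar F_0=\bar K$. By Step 2, $F_0$ and $K$ have the same Galois group inside ${\rm Aut}(\bar K)$, and hence $F_0^{\perf}=K^{\perf}$. This proves Theorem~\ref{thm:main}. \qed

\section{Sections and subfields}
\label{sect:appl}

\begin{proof}[Proof of Corollary~\ref{coro:main}]
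For (1), apply Theorem~\ref{thm:main} to the fixed field in $\bar M$ of the image of $\G_K$.

For (2), the isomorphism and its inverse are induced by places. Both composites induce the identity, so they are powers of Frobenius. Hence the places are isomorphisms.

For (3), take the place given by (1). Its restriction to $\bar K\subset\bar M$ induces the identity of $\G_K$, so it becomes the identity after a Frobenius twist. The values on $M$ are fixed by $\G_K$.
\end{proof}

\begin{lemm}
\label{lemm:exotic}
Let $K$ be a field of infinite transcendence degree over its prime field. There is a subfield $F\subset K$ such that $K/F$ is transcendental and the restriction $\G_K\ra\G_F$ is an isomorphism.
\end{lemm}

\begin{proof}
The transcendence degree $\nu$ of $K$ equals its cardinality. Enumerate the finite separable extensions of $K$ as $(K_\alpha)_{\alpha<\nu}$, allowing repetitions, and fix a transcendental element $z\in K$. We choose inductively a primitive element of each $K_\alpha$, such that $z$ and the non-leading coefficients of all their minimal polynomials are algebraically independent.

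At stage $\alpha$, let $e_1,\dots,e_n$ be a basis of $K_\alpha/K$. Let $M\subset K$ be generated by $z$, the coefficients chosen so far, and the structure constants of this basis. Its transcendence degree is less than $\nu$, so there are $t_1,\dots,t_n\in K$ algebraically independent over $M$. The conjugates of $\sum t_ie_i$ are obtained from the $t_i$ by an invertible matrix over $\bar M$. So they are distinct and algebraically independent over $M$. Their elementary symmetric functions are then algebraically independent as well.

Let $F$ be the algebraic closure in $K$ of the field generated by all the chosen coefficients. Then $z$ is transcendental over $F$. The restriction map is surjective because $F$ is algebraically closed in $K$. It is injective because each $K_\alpha$ is generated by an element algebraic over $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The implication (2)$\Rightarrow$(1) is part of Theorem~\ref{thm:main}. Assume that (2) fails, and take $F$ as in Lemma~\ref{lemm:exotic}. The inclusion $\iota:\bar F\ra\bar K$ is not surjective, and induces an isomorphism $\Psi_0:\G_K\ra\G_F$.

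If $F$ were a thickening of $K$, a surjective place $\phi:\bar F\ra\bar K\cup\{\infty\}$ would induce an isomorphism $\Psi_1:\G_K\ra\G_F$. By Corollary~\ref{coro:main}(2), $\Psi_1^{-1}\Psi_0$ is induced by an automorphism $\tau$ of $\bar K$. Then $\tau\circ\phi$ is surjective and induces $\Psi_0$. By Theorem~\ref{thm:main}, it agrees with $\iota$ up to Frobenius, which is a contradiction.
\end{proof}

\end{document}
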